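\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand\Z{\mathbf{Z}}
\newcommand\Q{\mathbf{Q}}
\newcommand\R{\mathbf{R}}
\newcommand\Kb{\overline{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cE{\mathcal{E}}
\newcommand\cV{\mathcal{V}}
\newcommand\cB{\mathcal{B}}
\newcommand\vp{\mathfrak{p}}
\newcommand\card{\operatorname{card}}
\newcommand\ord{\operatorname{ord}}
\newcommand\Log{\operatorname{Log}}
\newcommand\Res{\operatorname{Res}}
\newcommand\Tr{\operatorname{Tr}}

\title{\Large On Runge's theorem and polynomial bounds in Siegel's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
\textbf{Abstract.}
{\small We show that the $S$-integral points of a plane curve have size at most a fixed power of the size of its equation, as soon as the points at infinity form at least three Galois orbits. The exponent is effective and depends only on the number field, on $S$ and on the degree. The genus is arbitrary. Runge's method gives such a bound when there are more orbits than places in $S$; here three orbits suffice for every $S$. Fel'dman's theorem on the Thue equation is a special case. We deduce effective finiteness for a class of polynomial-exponential equations, and an effective lower bound for the denominators of rational points on any curve of negative Euler characteristic. The proof uses no linear forms in logarithms. Its geometric tool is an interpolation lemma obtained from Serre duality.}
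\end{quote}

\begin{quote}
\textbf{Keywords:}
{\small Siegel's theorem, Runge's method, Fel'dman's theorem, uniform bounds for $S$-integral points.}
\end{quote}

\section{Introduction.}\label{intro}

Let $U$ be an affine curve over a number field $K$, and let $S$ be a finite set of places of $K$ containing the archimedean ones. If the Euler characteristic $\chi(U)$ is negative, the theorem of C.L.~Siegel \cite{siegel}, completed by K.~Mahler, says that $U$ has finitely many $S$-integral points. Its proof gives no bound for their height.

Such a bound involves three data: the field, the set $S$ and the curve. A.~Surroca \cite{surroca} studied the first two. She showed that a bound linear in $\sum_{\vp\in S}\log N(\vp)$ and in the logarithm of the discriminant, for a single curve, would give a form of the $abc$ conjecture. We study the third. Here too one expects a linear bound for logarithmic heights, that is, a polynomial bound for the solutions in terms of the coefficients. For Weierstrass equations this is a conjecture of S.~Lang \cite{lang}.

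The theory of linear forms in logarithms treats curves that can be linked to a torus by finite morphisms and \'etale covers (cf.\ \cite{bilu} and \cite[\S\S5--6]{surroca}). A theorem of A.~Landesman and B.~Poonen \cite{lp} indicates that it cannot treat all curves. In positive genus it usually gives bounds exponential in the coefficients, as in the work of A.~Baker and J.~Coates \cite{bc} and of W.M.~Schmidt \cite{schmidt} in genus one.

Polynomial bounds have two classical sources. The first is C.~Runge's method \cite{runge}, made explicit over $\Z$ in \cite{hs} and \cite{walsh}. In the form given by E.~Bombieri \cite{bombieri83}, it applies when the number of Galois orbits of points at infinity exceeds $\card(S)$. The second is N.I.~Fel'dman's theorem \cite{feldman} on the Thue equation, with its analogues for the unit equation. It allows any $S$, but needs non-constant units on the curve. We remove both restrictions.

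Write $h$ for the absolute logarithmic height and, for $x\in K$, put
$$N_S(x)=\frac1{[K:\Q]}\sum_{\vp\notin S}\max\{0,-\ord_\vp x\}\log N(\vp).$$
Thus $N_S(x)=0$ exactly when $x$ is an $S$-integer. If $f\in K[X,Y]$ is absolutely irreducible, the zeros and poles of $X$ are always taken on the smooth projective model of the curve $f=0$.

\begin{thm}\label{main}
Given $K$, $S$ and an integer $n$, there is an effectively computable number $c=c(K,S,n)$ with the following property. Let $f\in K[X,Y]$ be absolutely irreducible, of degree at most $n$. Suppose that the poles of $X$ form at least three orbits under $\mathrm{Gal}(\Kb/K)$. Then every $(x,y)\in K^2$ with $f(x,y)=0$ satisfies
$$h(x)\le c\,\bigl(1+h(f)+N_S(x)\bigr).$$
In particular, $h(x)\le c\,(1+h(f))$ if $x$ is an $S$-integer.
\end{thm}

The number $c$ depends neither on the bad reduction of the curve nor on the fields of definition of the poles. If we only know that $X$ has three poles, the theorem applies over a field which separates them into three orbits. This gives the following extension of Fel'dman's theorem, which is the case where $G$ is constant.

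\begin{cor}\label{thue}
Let $F\in\Z[X,Y]$ be a form of degree $n$ with at least three pairwise non-proportional linear factors over $\mathbf C$. There is an effectively computable $c=c(F)$ with the following property. Let $G\in\Z[X,Y]$ have degree less than $n$ and coefficients of absolute value at most $B$, where $B\ge2$. If $F-G$ is absolutely irreducible, then the integer solutions of $F(x,y)=G(x,y)$ satisfy
$$\max\{|x|,|y|\}\le B^{c}.$$
\end{cor}

Because the bound is polynomial, the curve may move with the solution. A bound exponential in the coefficients would not give the next statement.

\begin{cor}\label{polyexp}
Let $a\ge2$ be an integer and let $f\in\Q[T,X,Y]$ be irreducible over the algebraic closure of $\Q(T)$. Suppose that $f(T,0,Y)$ is non-zero and has two non-associate irreducible factors in $\Q(T)[Y]$. Then the integers $t\ge0$ for which $f(t,a^t,y)=0$ has a solution $y\in\Q$ are bounded by an effectively computable number.
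\end{cor}

For a fixed curve, the hypothesis on the orbits disappears after passing to a cover.

\begin{cor}\label{denom}
Let $C$ be a smooth, projective, geometrically integral curve over $K$, let $\phi\in K(C)$ be non-constant, and let $U$ be the complement of its poles. Suppose that $\chi(U)<0$. There is an effectively computable $c=c(K,S,C,\phi)$ such that every $\xi\in U(K)$ satisfies
$$h(\phi(\xi))\le c\,\bigl(1+N_S(\phi(\xi))\bigr).$$
In particular, the $S$-integral points of $U$ have effectively bounded height.
\end{cor}

These results fall short of the uniform hypothesis of \cite{surroca}, and so of the $abc$ conjecture, because $N_S$ counts primes with multiplicity. Nor do we obtain an exponent independent of the curve when there are only one or two orbits. In particular we do not prove Lang's conjecture (cf.\ Remark \ref{limits}).

\smallskip

The proof compares a large point with a small $S$-unit, found by the box principle, which imitates a small real power of it. On the multiplicative group, this idea belongs to Bombieri's form of the Thue--Siegel principle \cite{bombieri93}, \cite{bcohen}. It also underlies the recent subexponential $abc$ bounds of R.~Zhang and H.~Pasten \cite{pasten}, where the monomials are taken in a thin strip, as they are here. The use of three points at infinity and of filtered Riemann--Roch spaces comes from the ineffective proof of Siegel's theorem by P.~Corvaja and U.~Zannier \cite{cz}.

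Two observations make these ideas work for a moving curve. First, no unit on the curve is needed: a divisor $P-Q$ of degree zero at infinity is enough, and sections of its multiples replace the powers of a unit. Second, although the degree of the auxiliary polynomial is proportional to the height of the point, its coefficients lie in a bounded number of Riemann--Roch spaces of bounded dimension. This is why $h(f)$ enters linearly.

\smallskip

The paper is organized as follows. Section \ref{notation} fixes the notation and constructs the auxiliary unit. Section \ref{local} gives estimates for local heights which are uniform in the curve. Section \ref{interpolation} contains the interpolation lemma, and Section \ref{proof} the proof of Theorem \ref{main}. The corollaries are proved in Section \ref{applications}.

\section{Notation and preliminaries.}\label{notation}

Put $d=[K:\Q]$ and let $D_K$ be the absolute value of the discriminant of $K$. For a place $v$, the absolute value $|\cdot|_v$ extends the usual one on $\Q$, and $w_v=[K_v:\Q_v]/d$. The product formula reads $\sum_vw_v\log|x|_v=0$. We put $\epsilon_v=1$ if $v$ is archimedean and $\epsilon_v=0$ otherwise, so that $\sum_vw_v\epsilon_v=1$.

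For a non-zero vector $\mathbf a$ we write $|\mathbf a|_v=\max_i|a_i|_v$ and $h(\mathbf a)=\sum_vw_v\log|\mathbf a|_v\ge0$. The height of a polynomial or of a linear form is that of its vector of coefficients, and the height of a number $x$ is that of $(1,x)$.

We use Siegel's lemma in the form of E.~Bombieri and J.~Vaaler \cite{bv} (see also \cite[\S2.9]{bg}).

\begin{lemma}\label{BV}
Let $V\subset K^N$ be the subspace defined by $r$ linear forms of height at most $B$. Then $V$ has a basis $\mathbf a_1,\dots,\mathbf a_M$ with
$$\sum_{i=1}^Mh(\mathbf a_i)\le r\Bigl(B+\frac12\log N\Bigr)+\frac M{2d}\log D_K.$$
\end{lemma}

On $\R^S$ we use the norm $\|\omega\|=\sum_{v\in S}w_v|\omega_v|$. For an $S$-unit $\gamma$ we put $\Log\gamma=(\log|\gamma|_v)_{v\in S}$.

\begin{lemma}\label{unit}
Let $\mu,\tau_1\ge1$. There is an effectively computable $\tau_2=\tau_2(K,S,\mu,\tau_1)$ with the following property. Let $S_1\subset S$, and let $\omega\in\R^S$ satisfy $\sum_{v\in S}w_v\omega_v=0$ and $\omega_v=0$ for $v\in S_1$. Then there are an $S$-unit $\gamma$ and a real number $\tau\in[\tau_1,\tau_2]$ such that
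$$\|\Log\gamma+\tau\omega\|\le1\qquad\text{and}\qquad|\gamma-1|_v\le\exp(-\mu)\quad(v\in S_1).$$
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{unit}.}
By Dirichlet's theorem, the vectors $\Log\gamma$ form a lattice in the hyperplane $\sum w_v\omega_v=0$. So there is a computable $\rho=\rho(K,S)$ such that, for every integer $i\ge0$, some $S$-unit $\gamma_i$ satisfies
$$\Log\gamma_i+i\tau_1\omega\in[-\rho,\rho]^S.$$
For $v\in S_1$, the number $\gamma_i$ then lies in the compact set $\{z\in K_v:\ |\log|z|_v|\le\rho\}$.

Cover each of these compact sets by finitely many sets of diameter at most $\exp(-\mu-\rho)$. Cover $[-\rho,\rho]^S$ by finitely many sets of diameter at most $1$. The number of product cells is at most a computable integer $I$, independent of $\omega$ and of $S_1$. Two indices $0\le i<i'\le I$ give the same cell. Take $\gamma=\gamma_{i'}/\gamma_i$, $\tau=(i'-i)\tau_1$ and $\tau_2=I\tau_1$. \hfill$\Box$

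\section{Local heights on a moving curve.}\label{local}

Let $f$ and $(x,y)$ be as in Theorem \ref{main}. Let $C$ be the smooth projective model, of genus $g$, and put
$$\eta=1+h(f).$$
Fix an integer $m\ge3$. In this section all implied constants are effective and depend only on $n$ and $m$. The symbol $O_v$ stands for a quantity at most $b_v$, where $b_v\ge0$ and $\sum_vw_vb_v=O(\eta)$.

Let $a_0(X)$ be the leading coefficient of $f$ in $Y$. Replacing $Y$ by $a_0(X)Y$, we may assume that $f$ is monic in $Y$. This changes neither $C$ nor $x$. The new polynomial has degree $O(1)$ and coefficients of height $O(\eta)$.

Let $f_Y=\partial f/\partial Y$. If $f_Y(x,y)=0$, then $x$ is a root of the discriminant of $f$ in $Y$, so $h(x)=O(\eta)$ and the theorem holds. We therefore assume $f_Y(x,y)\ne0$. Then $(x,y)$ defines a point $\xi\in C(K)$ which is not a pole of $X$.

Put $e=(n+1)!$. Then $e\ge2g+1$, and $e$ is divisible by the cardinality of each orbit of poles of $X$. Taking multiples of three orbits, we obtain \emph{three effective $K$-rational divisors $P,Q,R$ of degree $e$, with disjoint supports contained in the poles of $X$.} For integers $a,b,c$ we write
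$$\cL(a,b,c)=\{G\in K(C):\ \mathrm{div}(G)+aP+bQ+cR\ge0\}\cup\{0\}.$$

We call an algebraic number \emph{small} if its height is $O(\eta)$. We call a function \emph{small} if it has the form $A/f_Y^{\,r}$, where $r=O(1)$ and $A\in K[X,Y]$ has degree $O(1)$ and small coefficients. A product of $O(1)$ small functions is small.

If a small function lies in the span of $O(1)$ small functions, then it is a combination of them with small coefficients. Indeed, clearing denominators and reducing modulo $f$ gives a linear system of bounded size with small coefficients, and Cramer's rule applies. We use this fact repeatedly.

\begin{lemma}\label{bases}
For $|a|,|b|,|c|\le m$, the space $\cL(a,b,c)$ has a $K$-basis of small functions.
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{bases}.}
A function $G$ in this space is integral over $K[X]$. Write $f(X,T)/(T-Y)=\sum_i\beta_iT^i$ in $K(C)[T]$. For the trace from $K(C)$ to $K(X)$, the basis dual to $(Y^i)$ is $(\beta_i/f_Y)$. Hence
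$$G=A/f_Y,\qquad A=\sum_i\Tr(G\beta_i)\,Y^i.$$
Each trace is a polynomial in $X$. Its degree is $O(1)$, because $G\beta_i$ has poles of order $O(1)$.

Conversely, for a polynomial $A$ with these degree bounds, the condition $A/f_Y\in\cL(a,b,c)$ concerns only the poles of $X$ and the zeros of $f_Y$. It asks for the vanishing of $O(1)$ Puiseux coefficients of $A$ at these $O(1)$ points. The finite values of $X$ at these points are roots of the discriminant, hence small. The first $O(1)$ Puiseux coefficients of $Y$ are small too. Indeed, in Newton's algorithm each is a root of a non-zero polynomial whose coefficients are bounded polynomial expressions in the preceding ones, in the value of $X$ and in the coefficients of $f$.

So the coefficients of $A$ are subject to a linear system of bounded size with small coefficients. Its space of solutions is defined over $K$, since the divisor is. The reduced echelon basis of that space is $K$-rational, and its entries are quotients of minors of the system. They are therefore small. \hfill$\Box$

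\medskip

We fix such a basis for each triple $(a,b,c)$. Let $\cB_P$ consist of $1$ and the basis of $\cL(1,0,0)$, and put
$$\lambda_v(P)=\log\max_{\varphi\in\cB_P}|\varphi(\xi)|_v\ge0,\qquad h_P=\sum_vw_v\lambda_v(P).$$
We use the same notation for $Q$ and $R$.

\begin{lemma}\label{weil}
Let $|a|,|b|,|c|\le m$.

i) For a small function $G\in\cL(a,b,c)$ we have
$$\log|G(\xi)|_v\le a\lambda_v(P)+b\lambda_v(Q)+c\lambda_v(R)+O_v.$$

ii) The minimum of any two of $\lambda_v(P),\lambda_v(Q),\lambda_v(R)$ is $O_v$.

iii) If $a+b+c\ge1$, then $ah_P+bh_Q+ch_R\ge-O(\eta)$.

iv) Each of $\lambda_v(P),\lambda_v(Q),\lambda_v(R)$ is at most $O(1)\log\max\{1,|x|_v\}+O_v$.

v) We have $h(x)=O(h_R+\eta)$.
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{weil}.}

i) For two divisors of degree at least $2g+1$, multiplication of global sections is surjective \cite[Theorem 6]{mumford}. So, if $a,b,c\ge0$, the space $\cL(a,b,c)$ is spanned by the products of $a$ elements of $\cB_P$, $b$ elements of $\cB_Q$ and $c$ elements of $\cB_R$. The function $G$ is a combination of these products with small coefficients, which gives the bound. If $a<0$, apply the bound to $G\varphi^{-a}\in\cL(0,b,c)$ and take the maximum over $\varphi\in\cB_P$. Negative $b$ and $c$ are treated in the same way.

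ii) The spaces $\cL(2,1,0)$ and $\cL(1,2,0)$ meet in $\cL(1,1,0)$. By Riemann--Roch, their sum is $\cL(2,2,0)$. Decompose $\varphi^2\psi^2$ accordingly, for $\varphi\in\cB_P$ and $\psi\in\cB_Q$. By i),
$$2\lambda_v(P)+2\lambda_v(Q)\le\lambda_v(P)+\lambda_v(Q)+\max\{\lambda_v(P),\lambda_v(Q)\}+O_v.$$
This is the assertion for $P$ and $Q$. The other pairs are symmetric.

iii) The divisor $aP+bQ+cR$ has degree at least $2g$, so it has no base point. Some element of the basis is therefore non-zero at $\xi$. Apply i) and the product formula.

iv) Let $\varphi=A/f_Y$ belong to $\cB_P\cup\cB_Q\cup\cB_R$. Its characteristic polynomial $\Psi(X,T)$ over $K(X)$ lies in $K[X,T]$, is monic in $T$, and divides $\Res_Y(f,f_YT-A)$. By Gelfond's inequality for the height of a factor, it has degree $O(1)$ and small coefficients. Now use $\Psi(x,\varphi(\xi))=0$.

v) Take $\varphi\in\cB_R$ non-constant. Then $\Psi$ is a power of an irreducible polynomial which involves $X$. So $\Psi(X,\varphi(\xi))$ is a non-zero polynomial, and $x$ is a root of it. Since $h(\varphi(\xi))\le h_R$, the assertion follows. \hfill$\Box$

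\section{An interpolation lemma.}\label{interpolation}

This section is purely geometric. Let $k$ and $L$ be integers with
\begin{equation}\label{kL}
k\ge2e,\qquad L\ge32k.
\end{equation}
Put $\theta=32/L$, so that $\theta\le1/k$. For $0\le a,i\le L$ put
$$j_a=\lfloor a/k\rfloor,\qquad J=j_L,\qquad s_i=\lfloor\theta(L-i)\rfloor.$$
Let $\cV$ be the $K$-vector space of polynomials
\begin{equation}\label{F}
F(T)=\sum_{a=0}^LF_aT^a=\sum_{i=0}^LG_i\,(T-1)^i,\qquad G_i=\sum_{a\ge i}\binom aiF_a,
\end{equation}
such that
$$F_a\in\cL(j_a,-j_a,18)\quad\text{and}\quad G_i\in\cL(J,0,18-s_i)\qquad\text{for all }a,i.$$
What matters about the numbers $32$ and $18$ is that the second is a little more than half of the first.

\begin{prop}\label{surj}
The map $F\mapsto\sum_aF_a(\xi)T^a$ sends $\cV$ onto the space of polynomials of degree at most $L$ in $K[T]$.
\end{prop}

We deduce this from an inequality for polynomials over $\Kb(C)$. For $p\in C(\Kb)$, let $\kappa_p$ be the multiplicity of $p$ in $P+Q+R$. Put
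$$(c_p,r_p)=\begin{cases}(0,\ \kappa_p/k)&\text{if $p$ is in the support of $P$,}\\ (0,\,-\kappa_p/k)&\text{if $p$ is in the support of $Q$,}\\ (1,\ \kappa_p\theta)&\text{if $p$ is in the support of $R$,}\\ (0,\ 0)&\text{otherwise.}\end{cases}$$
Thus $\sum_pr_p=e\theta$. For a non-zero $\Phi\in\Kb(C)[W]$, write $\Phi=\sum_i\varphi_i\,(W-c_p)^i$ and define
$$\nu_p(\Phi)=\min_i\{\ord_p\varphi_i+ir_p\},\qquad\nu(\Phi)=\sum_p\nu_p(\Phi).$$
By Gauss's lemma, each $\nu_p$ is additive on products.

\begin{lemma}\label{zero}
For every non-zero $\Phi\in\Kb(C)[W]$ we have $\nu(\Phi)\le\frac12e\theta\deg\Phi$.
\end{lemma}

This is a form of the classical fact that, in characteristic zero, symmetric powers of a semistable bundle are semistable (cf.\ \cite{hartshorne}, and \cite{fw} for the role of semistability in Diophantine approximation). In rank two the discriminant gives a direct proof.

\medskip

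\noindent\textbf{Proof of Lemma \ref{zero}.}
Both sides are additive on products, and both vanish on $\Kb(C)^*$. So we may suppose that $\Phi$ is monic and irreducible, of degree $q\ge1$.

Let $q=1$ and $\Phi=W-\varphi$. Then $\nu_p(\Phi)=\min\{\ord_p(\varphi-c_p),r_p\}$. If $\varphi=0$, then $\nu(\Phi)=e/k-e/k=0$. If $\varphi$ is a non-zero constant, then $\nu(\Phi)\le-e/k+e\theta\le0$. If $\varphi$ is not constant, it has a pole. Since $\nu_p(\Phi)\le\min\{0,\ord_p\varphi\}+\max\{0,r_p\}$, we get $\nu(\Phi)\le-1+e/k+e\theta\le0$ by \eqref{kL}.

Let $q\ge2$, and let $\varphi_1,\dots,\varphi_q$ be the roots of $\Phi$. They are distinct. Extend $\ord_p$ to the splitting field and put $\sigma_i=\min\{\ord_p(\varphi_i-c_p),r_p\}$. Then $\nu_p(\Phi)=\sum_i\sigma_i$. As $\sigma_i\le r_p$, we have
$$\ord_p(\varphi_i-\varphi_j)\ge\min\{\sigma_i,\sigma_j\}\ge\sigma_i+\sigma_j-r_p.$$
Summing over the ordered pairs $i\ne j$ gives
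$$\ord_p(\mathrm{disc}\,\Phi)\ge2(q-1)\,\nu_p(\Phi)-q(q-1)\,r_p.$$
The discriminant is a non-zero function on $C$, so its orders add up to zero. Hence $2\nu(\Phi)\le qe\theta$. \hfill$\Box$

\medskip

\noindent\textbf{Proof of Proposition \ref{surj}.}
We may extend scalars to $\Kb$. Let $\pi$ denote a uniformizer at $p$. Let $\cE$ be the vector bundle of rank $L+1$ on $C$ whose generic fibre is the space of polynomials of degree at most $L$ in $T$, and which has at $p$ the local basis
$$\pi^{-j_a\kappa_p}\,T^a,\qquad\pi^{j_a\kappa_p}\,T^a,\qquad\pi^{(s_i-18)\kappa_p}(T-1)^i,\qquad T^a,$$
according as $p$ lies in the support of $P$, of $Q$, of $R$, or of none of them. Since $0\le j_a\le J$ and $s_i\ge0$, we have $H^0(C,\cE)=\cV\otimes\Kb$. The fibre of $\cE$ at $\xi$ is the space of all polynomials of degree at most $L$. So it suffices to prove that $H^1(C,\cE(-\xi))=0$.

Suppose not. By Serre duality there is a non-zero homomorphism $\ell:\cE\to\Omega^1_C(\xi)$. Fix a non-zero rational differential $\alpha$. Applying $\ell/\alpha$ to the coefficients of $(W-T)^L$, viewed as a polynomial in $W$, we obtain
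$$\Phi(W)=\sum_a(-1)^a\binom La\frac{\ell(T^a)}\alpha\,W^{L-a}=\sum_i(-1)^i\binom Li\frac{\ell((T-1)^i)}\alpha\,(W-1)^{L-i}.$$
This polynomial is non-zero. The local bases show that $\nu_p(\Phi)+\ord_p\alpha$ is at least
$$\begin{array}{ll}
\kappa_p\min_a\{j_a+(L-a)/k\}\ \ge\ \kappa_p(L/k-1)&\text{on the support of }P,\\[3pt]
\kappa_p\min_a\{-j_a-(L-a)/k\}\ \ge\ -\kappa_pL/k&\text{on the support of }Q,\\[3pt]
\kappa_p\min_i\{18-s_i+\theta(L-i)\}\ \ge\ 18\,\kappa_p&\text{on the support of }R.
\end{array}$$
It is at least $-1$ at $\xi$ and at least $0$ elsewhere. Summing over $p$,
$$\nu(\Phi)\ge17e-1-(2g-2)>16e.$$
But Lemma \ref{zero} gives $\nu(\Phi)\le e\theta L/2=16e$, a contradiction. \hfill$\Box$

\section{From three orbits to a polynomial bound.}\label{proof}

\noindent\textbf{Proof of Theorem \ref{main}.}
We keep the notation of Section \ref{local}. Put
$$c_0=256e+6,\qquad\mu=64\,d\,c_0,\qquad\tau_1=128\,c_0.$$
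Let $\tau_2$ be given by Lemma \ref{unit}, and take $m=\lceil2\tau_2\rceil$ in Section \ref{local}. From now on, implied constants are effective and depend only on $K$, $S$ and $n$. Put
$$H=h_R,\qquad E=\eta+N_S(x).$$
By Lemma \ref{weil}~v), it suffices to prove that $H=O(E)$. We may therefore assume that $H/E$ exceeds any given constant of this kind. Since $E\ge1$, the same then holds for $H$.

\medskip

\noindent\textbf{The direction of the point.}
Put $u_v=\lambda_v(P)-\lambda_v(Q)$ for every place $v$, let $u=(u_v)_{v\in S}$, and let
$$S_1=\{v\in S:\ \lambda_v(R)>\max\{\lambda_v(P),\lambda_v(Q)\}\}.$$
By Lemma \ref{weil}~ii), $\lambda_v(P)$ and $\lambda_v(Q)$ are $O_v$ for $v\in S_1$, and $\lambda_v(R)$ is $O_v$ for $v\in S\setminus S_1$. By Lemma \ref{weil}~iv),
\begin{equation}\label{outside}
\sum_{v\notin S}w_v\bigl(\lambda_v(P)+\lambda_v(Q)+\lambda_v(R)\bigr)=O(E).
\end{equation}
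Consequently
\begin{equation}\label{mass}
\sum_{v\in S_1}w_v\lambda_v(R)\ge H-O(E).
\end{equation}
Apply Lemma \ref{weil}~iii) to the triples $(-2,0,3)$, $(0,-2,3)$ and $(\pm m,\mp m,1)$. Together with \eqref{outside}, this gives
\begin{equation}\label{usize}
\|u\|\le3H+O(E)\le4H,\qquad\Bigl|\sum_{v\in S}w_vu_v\Bigr|\le\frac Hm+O(E).
\end{equation}

Starting from $u/H$, replace the coordinates in $S_1$ by $0$. If $S_1\ne S$, also change one coordinate outside $S_1$ so that the weighted sum of the coordinates vanishes. The resulting vector $\omega$ satisfies the hypotheses of Lemma \ref{unit}, and
$$\|\omega-u/H\|\le\frac1m+O(E/H)\le\frac1{\tau_2}.$$
Let $\gamma$ and $\tau$ be given by that lemma, and put
$$k=\lceil H/\tau\rceil,\qquad L=\lfloor H/c_0\rfloor.$$
As $H$ is large, we have $k\ge2e$ and $32k\le64H/\tau_1=H/(2c_0)\le L$. So \eqref{kL} holds. Moreover $J\le L/k\le\tau_2\le m$, so Section \ref{local} applies to all the spaces which occur in the definition of $\cV$.

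We need two properties of $\gamma$. First, $|\tau/H-1/k|\le\tau^2/H^2$. Hence, for $H\ge4\tau_2^2$,
\begin{equation}\label{parallel}
\|\Log\gamma+u/k\|\le\|\Log\gamma+\tau\omega\|+\tau\|\omega-u/H\|+\frac{\tau^2}{H^2}\|u\|\le3.
\end{equation}
Second, $\lambda_v(R)\le dH$ and $\theta=32/L\le64c_0/H$, so $\theta\lambda_v(R)\le\mu$. Hence
\begin{equation}\label{close}
|\gamma-1|_v\le\exp(-\theta\lambda_v(R))\qquad(v\in S_1).
\end{equation}

\medskip

\noindent\textbf{The auxiliary polynomial.}
We identify $F\in\cV$ with the vector of the coordinates of all the $F_a$ in the fixed bases of the spaces $\cL(j_a,-j_a,18)$. This vector has $N\le(L+1)(18e+1)$ entries, and it defines $|F|_v$ and $h(F)$.

Consider the inclusions of $\cL(j,-j,18)$, for $0\le j\le J$, and of $\cL(J,0,18-s)$, for $0\le s\le32$, into $\cL(J,0,18)$. There are $O(1)$ of them, and their matrices in the fixed bases have small entries. The subspace $\cL(J,0,18-s)$ has codimension at most $32e$. It is therefore cut out by at most $32e$ linear forms with small coefficients. The coordinates of its elements in its own basis are also given by linear forms with small coefficients.

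By \eqref{F}, it follows that $\cV\subset K^N$ is defined by at most $32e(L+1)$ linear forms. Each coefficient of these forms is a binomial coefficient $\binom ai\le2^L$ times one of $O(1)$ small numbers. So the forms have height at most $L\log2+O(\eta)$. By Lemma \ref{BV}, the space $\cV$ has a basis whose heights add up to at most
$$(L+1)\bigl(32eL+O(\eta)\bigr).$$

For $0\le b\le L/8$, consider the linear form on $\cV$ given by
\begin{equation}\label{Delta}
\Delta_b(F)=\sum_{a\ge b}\binom abF_a(\xi)\,\gamma^a=\gamma^b\sum_{i\ge b}\binom ibG_i(\xi)\,(\gamma-1)^{i-b}.
\end{equation}
It is $\gamma^b$ times the $b$-th Taylor coefficient at $T=\gamma$ of $\sum_aF_a(\xi)T^a$. By Proposition \ref{surj}, these $\lfloor L/8\rfloor+1$ forms are linearly independent. So at least $(L+1)/8$ vectors of our basis lie outside their common kernel. Taking one of least height among them, we obtain $F\in\cV$ and $b\le L/8$ such that
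\begin{equation}\label{hF}
\Delta:=\Delta_b(F)\ne0,\qquad h(F)\le256\,eL+O(\eta).
\end{equation}

\medskip

\noindent\textbf{The product formula.}
Note that $\sum_{a\le L}\binom ab\le2^{L+1}$. For $v\notin S_1$ we use the first expression in \eqref{Delta}. By Lemma \ref{weil}~i),
\begin{equation}\label{far}
\log|\Delta|_v\le\log|F|_v+\epsilon_v(L+1)\log2+M_v+18\lambda_v(R)+O_v,
\end{equation}
where $M_v=\max_a\{j_au_v+a\log|\gamma|_v\}$. The terms $18\lambda_v(R)$ with $v\notin S_1$ contribute $O(E)$ in total. For $v\notin S$ we have $|\gamma|_v=1$, so $M_v\le J\lambda_v(P)$; these terms contribute $O(E)$ by \eqref{outside}. For $v\in S\setminus S_1$, we use $|j_a-a/k|\le1$ to get
$$M_v\le|u_v|+L\,\bigl|\log|\gamma|_v+u_v/k\bigr|.$$
By \eqref{usize} and \eqref{parallel}, we conclude that
\begin{equation}\label{Msum}
\sum_{v\notin S_1}w_v\bigl(M_v+18\lambda_v(R)\bigr)\le3H+3L+O(E).
\end{equation}

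For $v\in S_1$ we use the second expression in \eqref{Delta}. Expand $G_i$ in the basis of $\cL(J,0,18-s_i)$, and recall that $J\lambda_v(P)=O_v$. By Lemma \ref{weil}~i),
$$\log|G_i(\xi)|_v\le\log|F|_v+\epsilon_v(L+1)\log2+(18-s_i)\lambda_v(R)+O_v.$$
Since $s_i\ge31-\theta i$ and $\theta b\le4$, we have
$$18-s_i-\theta(i-b)\le-9\qquad(b\le i\le L).$$
By \eqref{close}, which also gives $|\gamma|_v\le2^{\epsilon_v}$, it follows that
\begin{equation}\label{near}
\log|\Delta|_v\le\log|F|_v+3\epsilon_v(L+1)\log2-9\lambda_v(R)+O_v\qquad(v\in S_1).
\end{equation}

Multiply \eqref{far} and \eqref{near} by $w_v$ and sum over all places. Using \eqref{mass}, \eqref{hF} and \eqref{Msum}, we obtain
\begin{align*}
0=\sum_vw_v\log|\Delta|_v&\le h(F)+3(L+1)\log2+3H+3L-9H+O(E)\\
&\le c_0L-6H+O(E)\\
&\le-5H+O(E).
\end{align*}
Hence $H=O(E)$, and Theorem \ref{main} is proved. \hfill$\Box$

\section{Applications.}\label{applications}

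\subsection{Equations with a fixed leading form.}

\noindent\textbf{Proof of Corollary \ref{thue}.}
After a substitution in $\mathrm{SL}_2(\Z)$ depending only on $F$, we may assume $F(0,1)\ne0$. Let $K$ be the splitting field of $F$ and let $S$ be its set of archimedean places. On the curve $F=G$, the values of $Y/X$ at the poles of $X$ are the roots of $F(1,T)$. There are at least three of them and they lie in $K$. So the poles of $X$ form at least three orbits over $K$.

Theorem \ref{main} gives $\log\max\{1,|x|\}=O(\log B)$. The same bound follows for $y$, which is a root of $F(x,Y)-G(x,Y)$. \hfill$\Box$

\medskip

For example, the integer points of the absolutely irreducible cubics
$$x^3-2y^3=a_1x^2+a_2xy+a_3y^2+a_4x+a_5y+a_6\qquad(a_i\in\Z)$$
are bounded by a fixed power of $2+\max|a_i|$. Runge's condition fails here, and the general bound of \cite{schmidt} is exponential in the $a_i$.

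\subsection{Polynomial-exponential equations.}

We first give the form of Theorem \ref{main} adapted to $S$-units.

\begin{prop}\label{sunits}
Let $f\in K[X,Y]$ be absolutely irreducible, of degree at most $n$. Suppose that the zeros and the poles of $X$ together form at least three Galois orbits. Then every solution of $f(x,y)=0$ in an $S$-unit $x$ and $y\in K$ satisfies $h(x)\le c\,(1+h(f))$, with $c=c(K,S,n)$ effectively computable.
\end{prop}

\noindent\textbf{Proof of Proposition \ref{sunits}.}
The poles of $X'=X+1/X$ are the zeros and the poles of $X$. Since $[K(C):K(X')]\le2n$, the primitive element theorem gives an integer $0\le j\le4n^2$ such that $X'$ and $Y'=Y+jX$ generate $K(C)$. Their minimal relation $f^*(X',Y')$ is absolutely irreducible. It divides the non-zero polynomial
$$\Res_X\bigl(X^2-X'X+1,\ f(X,Y'-jX)\bigr),$$
so it has degree $O(1)$ and height $O(1+h(f))$. The point $(x+1/x,\,y+jx)$ is a zero of $f^*$, and $x+1/x$ is an $S$-integer. Apply Theorem \ref{main} and the relation $h(x+1/x)=2h(x)+O(1)$. \hfill$\Box$

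\medskip

\noindent\textbf{Proof of Corollary \ref{polyexp}.}
Let $t$ exceed a computable bound. By the Bertini--Noether theorem, $f_t=f(t,X,Y)$ is absolutely irreducible. The two factors of $f(T,0,Y)$ specialize to coprime non-constant polynomials over $\Q$. Above their roots lie two different orbits of zeros of $X$, and the poles of $X$ give a third orbit.

Apply Proposition \ref{sunits} with $K=\Q$ and with $S$ consisting of $\infty$ and the primes dividing $a$. As $h(f_t)=O(\log t)$, we obtain $t\log a=O(\log t)$. This bounds $t$. \hfill$\Box$

\medskip

For example, $6^{5t}+t\,6^t+1$ is a square for only finitely many integers $t\ge0$, and they can be computed. The curve $Y^2=X^5+tX+1$ has genus two and moves with $t$. There are three orbits and three places, so Runge's condition fails again.

\subsection{Arbitrary curves.}

\noindent\textbf{Proof of Corollary \ref{denom}.}
If $\phi$ has at least three poles, put $C'=C$. Otherwise $C$ has positive genus, and we let $C'\to C$ be a geometrically connected \'etale cover of degree at least three, defined over a finite extension of $K$. One can take the pull-back of multiplication by $2$ on the Jacobian. In both cases, the pull-back $X$ of $\phi$ to $C'$ has at least three poles.

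By the Chevalley--Weil theorem, which is effective \cite{bss}, the points of $C'$ above $C(K)$ generate fields of computably bounded degree and discriminant. By Hermite's theorem they all lie in one computable number field $K'$. Enlarge $K'$ so that the poles of $X$ are rational over it, and let $S'$ be the set of its places above $S$.

Choose $Y$ integral over $K'[X]$ with $K'(C')=K'(X,Y)$, and let $f(X,Y)$ be its minimal polynomial. A point of $C'$ above $\xi\in U(K)$ gives a solution $(x,y)\in K'^2$ of $f=0$ with $x=\phi(\xi)$. Since $N_{S'}(x)=N_S(x)$, Theorem \ref{main} gives the result. \hfill$\Box$

\begin{remark}
Suppose that $\phi(\xi)$ is $S^*$-integral for some $S^*\supset S$, with poles of order at most $r$ at the primes outside $S$. Then Corollary \ref{denom} gives
$$h(\phi(\xi))\le c\,r\sum_{\vp\in S^*}\log N(\vp)+c,$$
with $c$ independent of $S^*$ and of $r$. So, over the ground field, the inequality of the uniform hypothesis of \cite{surroca} holds on every curve with $\chi(U)<0$ for the points whose multiplicities are bounded outside a fixed set of places.
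\end{remark}

\begin{remark}\label{limits}
With fewer than three orbits, Theorem \ref{main} is false as it stands, as the curve $X^2-2Y^2=1$ shows. It may remain true when $\chi(U)<0$, but our proof does not give this. With one orbit, the curve $Y^2=X^3+k$ would give the weak form of Hall's conjecture, $|x|\le(2|k|)^c$. With two orbits, Proposition \ref{sunits} for the curve $AY^2=X+1$ would show that the squarefree part of $2^t+1$ grows exponentially with $t$.
\end{remark}

\end{document}
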